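# POLARIZATIONS AND MONODROMY OF ABELIAN VARIETIES OVER COMPLEX FUNCTION FIELDS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we bound polarizations, isogenies, and congruences of abelian varieties over the function field $K$ of a complex curve. The bounds depend only on the dimension $g$ and the gonality $d$ of the curve, and they are polynomial in $d$. Nothing is assumed about the number or type of the bad fibers.

The main result (Theorem 6.3) is that, for every $g$-dimensional abelian variety $A$ over $K$, the ring spanned by the monodromy on $H_1(A,\mathbf Z)$ has discriminant at most $(2d)^{c}$, where $c$ depends only on $g$. After increasing $c$, we deduce two consequences.

- If $A[m]\cong A'[m]$ as Galois modules for one integer $m>(2d)^c$, then $A$ and $A'$ have isomorphic rational monodromy representations. They are isogenous if the monodromy of $A$ has no unitary part (Theorem 8.1). This is the geometric Frey–Mazur conjecture in every dimension, with a polynomial bound.
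- If $A$ is rigid in the sense of Faltings, then $A$ has a polarization of degree at most $(2d)^c$. The same bound holds for the discriminant of its endomorphism ring, and for the least degree of an isogeny to any given member of its isogeny class (Theorem 8.2).

Silverberg and Zarhin [26] constructed isogeny classes over $\bar{\mathbf F}_p(t)$ in which a prescribed odd prime $\ell$ divides the degree of every polarization. Howe [12] gave examples in characteristic zero. Their dimensions grow with $\ell$. This raises the question of whether polarization degrees are bounded once the dimension and the field are fixed.

Over number fields, Rémond [24] showed that such a bound would follow from Coleman's conjecture on endomorphism rings (see also [21]). The known estimates involve the Faltings height [18], [9]. Theorem 8.2 answers the question for rigid abelian varieties over complex function fields. In §7 we show that rigidity cannot be replaced by the vanishing of the $K/\mathbf C$-trace, and that a power of $d$ is needed.

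When the curve and the set of bad places are fixed, finiteness results are due to Faltings [7] and Deligne [6]. Bakker and Tsimerman proved the geometric Frey–Mazur conjecture for elliptic curves [2] and for abelian surfaces with quaternionic multiplication [3]. Looper and Yap [17] recently bounded rational torsion in terms of $g$ and $d$. Gao and Gu [8] and Huang [13] obtained torsion bounds polynomial in the genus. For isogenies and polarizations in arbitrary dimension, we know of no published bound independent of the bad places.

The proof has two stages. In §6 we show that if a curve in Siegel moduli space has small gonality, then a simple factor of its monodromy group is also a factor for a curve of small *degree*. In §5 we treat curves of small degree by counting their monodromy groups. Both stages use Theorem 4.1. It produces a hypersurface of controlled degree containing a given curve, when that curve often meets a small part of a divisor on an étale cover.

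Several ideas come from earlier work. Hwang and To [14], and then [2], studied gonality through the contact of $C\times_{\mathbf P^1}C$ with the diagonal. The use of a Szpiro inequality to find many bad places of small multiplicity is as in [11] and [17]. Kollár [15] used large étale covers to construct sections. Proposition 5.2 is a quantitative form of Tate's argument [27], and we rely on Zarhin's trick [28]. The geometry of numbers in §8 follows [18], [9], and [24].

We do not compute $c$, and we prove nothing over number fields or in positive characteristic.

## 2. Definitions and notation

A quantity is *bounded* if it is bounded in terms of $g$, or of the ranks of the lattices and algebras under discussion. The letter $c$ denotes a bounded positive constant, which may change from line to line. For $D\ge1$, write $x\preceq D$ if $x\le(2D)^c$.

The discriminant $\operatorname{disc}\mathcal O$ of an order in a semisimple $\mathbf Q$-algebra is the absolute value of the determinant of its regular trace form. Using the trace on a faithful module of bounded dimension changes it by a bounded factor. If $\Lambda$ is a lattice and $N\subseteq\mathrm{GL}(\Lambda_{\mathbf Q})$ is a connected semisimple group, let $\mathbf Q[N]$ be its linear span, and let
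$$\mathcal O(N,\Lambda)=\mathbf Q[N]\cap\operatorname{End}(\Lambda).$$

Suppose $C$ is a smooth projective connected complex curve, $K=\mathbf C(C)$, and $A$ is an abelian variety over $K$ with good reduction on a dense open set $U$. Let $\Lambda$ be the first integral homology group of a fiber, and let $V=\Lambda_{\mathbf Q}$. Let $\Gamma\subseteq\mathrm{GL}(\Lambda)$ be the image of $\pi_1(U)$. It acts semisimply on $V$ (§4.2 of [5]).

**Definition 2.1.** The *monodromy ring* of $A$ is the span $\mathbf Z[\Gamma]\subseteq\operatorname{End}(\Lambda)$. We say $A$ is *rigid* if $\operatorname{End}_K(A)=\operatorname{End}_\Gamma(\Lambda)$ (see [7] and [25]). We say $A$ *has no unitary part* if $V_{\mathbf C}$ has no nonzero unitary subrepresentation.

**Remark 2.2.** By §4.4 of [5], abelian schemes over $U$ correspond to polarizable integral variations of Hodge structure of type $\{(-1,0),(0,-1)\}$. Further, $\operatorname{Hom}_\Gamma(\Lambda,\Lambda')$ is a Hodge structure whose integral classes of type $(0,0)$ form $\operatorname{Hom}_K(A,A')$. A flat homomorphism of type $(1,-1)$ has image of a single Hodge type, so its image is unitary. Thus if $A$ has no unitary part, then $\operatorname{Hom}_\Gamma(\Lambda,\Lambda')=\operatorname{Hom}_K(A,A')$ for all $A'$, and in particular $A$ is rigid.

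This applies if $\Gamma$ is Zariski dense in $\mathrm{Sp}_{2g}$. It also applies if each $K$-simple factor of $A$ has a place where the reduction is not potentially good. Indeed, the complex constituents of such a factor are Galois conjugate, so each has a nontrivial unipotent monodromy element.

Let $X$ be the quotient of Siegel space $\mathfrak H_g$ by the principal congruence subgroup of level $3$. Fix a smooth projective compactification $\bar X$ with simple normal crossings boundary, and fix a projective embedding. Groups of integer matrices congruent to $1$ modulo $3$ are neat, and hence have connected Zariski closure. The local monodromies along the boundary are unipotent.

**Definition 2.3.** A *family* is a morphism $\varphi:U\to X$ from a smooth connected curve. Its *degree* is the degree of the pullback of $\mathcal O_{\bar X}(1)$ to $C$. We write $\psi$ for the perfect alternating form on $\Lambda$, $G$ for the Zariski closure of $\Gamma$, and $\mathfrak g$ for the Lie algebra of $G$.

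We use a finite list of auxiliary varieties $Y$. One *of the first kind* is the blow-up of $\bar X$ along an intersection of boundary components. The one *of the second kind* is the blow-up of $\bar X\times\bar X$ along the diagonal. Let $\Xi\subset Y$ be the inverse image of the center, and let $Y_0$ be the inverse image of $X$ (respectively, $X\times X$). Embed $Y$ by the pullback of an ample divisor, minus $\Xi$. Lifting a curve not contained in the center multiplies its degree by at most $c$.

**Definition 2.4.** Suppose $W\subseteq Y$ is an irreducible closed subvariety meeting $Y_0-\Xi$. Fix a hypersurface of degree $\preceq\deg W$ which contains $\Xi$, $Y-Y_0$, and the singular locus of $W$, but does not contain $W$. Let $W^\circ$ be its complement in $W$.

Let $M_W$ be the monodromy group of $W^\circ$, a subgroup of $\mathrm{Sp}(\Lambda)$ (respectively, $\mathrm{Sp}(\Lambda)^2$). Let $M_W^+$ be $M_W$ (respectively, its first projection). Write $\mathbf M_W$ and $\mathbf M_W^+$ for their Zariski closures.

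## 3. Lemmas

We first record the facts we need from Hodge theory. See [5], [1], and [19] for (a)–(c), and [7] and [6] for (d).

**Theorem 3.1.** *Suppose $S$ is a smooth connected variety with a morphism to $X$, and $G$ is the Zariski closure of its monodromy group.*

(a) *The group $G$ is connected and semisimple. Its Lie algebra and its commutant are subvariations of Hodge structure of $\operatorname{End}(V)$.*

(b) *A $G$-invariant tensor of type $(0,0)$ at one point has that type everywhere. A rational tensor of type $(0,0)$ on the whole universal cover of $S$ is $G$-invariant.*

(c) *The universal cover of $S$ maps into one orbit $\Omega$ of $G(\mathbf R)^0$ in $\mathfrak H_g$. This orbit is a closed complex submanifold with tangent space $\mathfrak g^{-1,1}$. If $G=NN'$ is an almost direct product, then $\Omega$ is the product, as a complex manifold, of orbits of $N(\mathbf R)^0$ and $N'(\mathbf R)^0$.*

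(d) *A nonconstant family on a curve of genus $q$ with $s$ punctures has Hodge bundle of degree at most $\frac g2(2q-2+s)$.*

The degree of a family and the degree of its Hodge bundle are within bounded factors of each other. This holds because the Hodge line bundle is the pullback of an ample class from the Baily–Borel compactification, by a morphism which is an isomorphism over $X$. The degree of the Hodge bundle is additive, and depends only on the real variation of Hodge structure. We also use Borel's theorem [4] that holomorphic maps $U\to X$ are algebraic.

**Theorem 3.2** (Nori [20], Theorems B and C and Remark 3.6). *Suppose $\ell$ is a prime which is large in terms of $n$, and $M\subseteq\mathrm{GL}_n(\mathbf F_\ell)$. Let $S$ be the algebraic group generated by the one-parameter subgroups $t\mapsto x^t$, for $x\in M$ of order $\ell$. Then $M\cap S(\mathbf F_\ell)$ has bounded index in $S(\mathbf F_\ell)$, and $M/(M\cap S(\mathbf F_\ell))$ has an abelian normal subgroup of bounded index.*

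The group $S$ is a product of boundedly many of these one-parameter subgroups, so it is defined by equations of bounded degree.

**Lemma 3.3.** *Suppose $\mathcal O$ and $\mathcal O'$ are orders of discriminant at most $\delta$ in semisimple algebras.*

(a) *The order $\mathcal O\otimes\mathcal O'$, the torsion-free quotients of $\mathcal O$, and the orders of $\mathcal O_{\mathbf Q}$ containing $\mathcal O$ have discriminant $\preceq\delta$.*

(b) *If $L$ is an $\mathcal O$-lattice, then $\operatorname{disc}\operatorname{End}_{\mathcal O}(L)\preceq\delta$.*

(c) *If $L$ and $L'$ are $\mathcal O$-lattices with $L_{\mathbf Q}\cong L'_{\mathbf Q}$, then some $\mathcal O$-linear injection $L\to L'$ has index $\preceq\delta$.*

*Proof.* For quotients, note that $\mathcal O$ lies in the product of its images in two complementary factors of $\mathcal O_{\mathbf Q}$. The rest of (a) is immediate.

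For (b) and (c) we may take $\mathcal O$ maximal, since this changes the order and the lattices by indices $\preceq\delta$. We use [23]. The ring $\operatorname{End}_{\mathcal O}(L)$ is a maximal order. Its simple factors have the same centers and local invariants as simple factors of $\mathcal O_{\mathbf Q}$. The formula for the discriminant of a maximal order gives (b).

For (c), decompose the lattices to reduce to the case where $L_{\mathbf Q}$ is simple. Then $I=\operatorname{Hom}_{\mathcal O}(L,L')$ is a fractional right ideal of the maximal order $E=\operatorname{End}_{\mathcal O}(L)$ in a division algebra, and $IL=L'$. Minkowski's theorem, for the norm given by a positive involution of $E_{\mathbf R}$, gives $0\neq f\in I$ with $[I:fE]\preceq\delta$. □

If $\delta=\operatorname{disc}\mathcal O$, let $x_i$ be a basis of $\mathcal O$, and let $y_i$ be the dual basis for the regular trace. We will use the standard identities
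$$\delta y_i\in\mathcal O,\qquad \sum x_iy_i=1,\qquad \sum xx_i\otimes y_i=\sum x_i\otimes y_ix\quad(x\in\mathcal O).\tag{1}$$

**Lemma 3.4.** *Suppose $\Gamma\subseteq\mathrm{GL}(\Lambda)$ has connected semisimple Zariski closure $G$, and $N$ is a connected normal $\mathbf Q$-subgroup of $G$. Then $\operatorname{disc}\mathcal O(N,\Lambda)\preceq\operatorname{disc}\mathbf Z[\Gamma]$.*

*Proof.* Let $\mathcal O=\mathcal O(N,\Lambda)$ and $n=\operatorname{rank}\Lambda$, and take traces on $\Lambda$. Let $m$ be the largest elementary divisor of the trace form on $\mathcal O$. The ideal
$$\mathfrak c=\{x\in\mathcal O:\operatorname{tr}(x\mathcal O)\subseteq m\mathbf Z\}$$
is normalized by $\Gamma$, and contains an element $x_0$ which is primitive in $\operatorname{End}(\Lambda)$.

By Newton's identities, $n!\,x^n\in m\operatorname{End}(\Lambda)$ for $x\in\mathfrak c$. The Nagata–Higman theorem [10] says that, for $\mathbf Q$-algebras without unit, the identity $x^n=0$ implies $x_1\cdots x_k=0$ with $k=2^n-1$. Clearing denominators gives a bounded integer $c\ge1$ with $c\,\mathfrak c^k\subseteq m\operatorname{End}(\Lambda)$.

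For $\gamma\in\Gamma$ we have $(x_0\gamma)^k\in\mathfrak c^k\gamma^k$. Thus $c\lambda^k/m$ is an algebraic integer for every eigenvalue $\lambda$ of $x_0\gamma$, and so $m$ divides $c\operatorname{tr}(x_0\gamma)^k$. If $t$ is the greatest common divisor of these traces, then $m\mid ct^k$. Since $x_0/t$ lies in the dual of $\mathbf Z[\Gamma]$ and $x_0$ is primitive, $t\preceq\operatorname{disc}\mathbf Z[\Gamma]$. □

**Lemma 3.5.** *In the setting of Lemma 3.4, let $N'$ be the connected normal subgroup complementary to $N$, and let $\delta=\operatorname{disc}\mathcal O(N,\Lambda)$. Then on a subgroup of $\Gamma$ of index $\preceq\delta$ we can write $\gamma=u(\gamma)u'(\gamma)$, where $u$ and $u'$ are homomorphisms to $N(\mathbf R)^0$ and $N'(\mathbf R)^0$ whose values preserve $\Lambda$ and are congruent to $1$ modulo $3$.*

*Proof.* Let $\mathcal O=\mathcal O(N,\Lambda)$, let $\mathcal Z$ be its center, and let $\tilde{\mathcal Z}$ be the maximal order of $\mathcal Z_{\mathbf Q}$. Conjugation by $\Gamma$ preserves $\mathcal O$ and fixes $\mathcal Z$ pointwise. We shrink $\Gamma$ several times, each time by an index $\preceq\delta$.

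First assume $\Gamma$ is trivial modulo $3\delta^2$. Let
$$I_\gamma=\{u\in\mathcal O:\gamma x\gamma^{-1}u=ux\ \text{ for all }x\in\mathcal O\}.$$
By (1), $I_\gamma$ contains $\sum\gamma x_i\gamma^{-1}y_i\in1+\delta\mathcal O$, which is a unit at the primes dividing $\delta$. At the other primes $\mathcal O$ is an Azumaya algebra, so $I_\gamma$ locally contains a unit by the Skolem–Noether Theorem. Hence $\gamma\mapsto[I_\gamma]$ is a homomorphism to $\operatorname{Pic}(\mathcal Z)$, a group of order $\preceq\delta$. On its kernel, $\gamma$ acts on $\mathcal O$ as conjugation by some $u\in\mathcal O^\times$, unique up to $\mathcal Z^\times$.

The group $\tilde{\mathcal Z}^\times/\operatorname{Nrd}(\mathcal Z^\times)$ has order $\preceq\delta$, so we may assume $\operatorname{Nrd}(u)=1$. This determines $u$ up to a root of unity. After shrinking again, there is a unique choice with $u\equiv1\pmod3$. Then $u$ and $u'(\gamma)=u(\gamma)^{-1}\gamma$ are homomorphisms, and their images have connected Zariski closure.

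Write $\gamma=\nu\nu'$ with $\nu\in N(\bar{\mathbf Q})$ and $\nu'\in N'(\bar{\mathbf Q})$. Then $\nu^{-1}u(\gamma)$ is central in $\mathcal O_{\bar{\mathbf Q}}$ and has reduced norm $1$, so it lies in a fixed finite group. By connectedness, $u$ takes values in $N$. The values of $u'$ lie in $G$ and centralize $N$, so they lie in $N'$. A further bounded index puts both images in the real identity components. □

**Lemma 3.6.** *Suppose $\varphi$ is a family. On a cover of $U$ of bounded degree there is a family with rational variation $V^{16g}$, whose lattice $\Lambda_2$ satisfies $\mathcal O(G,\Lambda_2)=\mathbf Z[\Gamma]$.*

*Proof.* The left $\Gamma$-module $\mathbf Q[G]$ is a summand of $\operatorname{End}(V)\cong V^{2g}$. Thus $V^{2g}$ has a $\Gamma$-stable lattice $\Lambda_1$ with $\mathbf Z[\Gamma]$ as a summand. By Zarhin's trick [28], the abelian scheme with lattice $\Lambda_2=(\Lambda_1\oplus\Lambda_1^\vee)^4$ has a principal polarization. An element of $\mathbf Q[G]$ preserving $\Lambda_2$ preserves $\mathbf Z[\Gamma]$, and hence lies in it. Finally, trivialize $\Lambda_2/3\Lambda_2$. This does not change $G$. □

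For a connected semisimple group $G\subseteq\mathrm{SL}_{n,\mathbf Q}$, let $G_\ell$ be the special fiber of its closure in $\mathrm{SL}_{n,\mathbf Z_\ell}$. For $M\subseteq\mathrm{SL}_n(\mathbf Z)$, let $M_\ell$ be its image modulo $\ell$. From now on, $\ell$ is always assumed larger than a suitable bounded constant.

**Lemma 3.7.** *The group $G_\ell$ is smooth, has bounded degree, and is the zero set of polynomials of bounded degree over $\mathbf F_\ell$. Its Lie algebra is the reduction of $\mathfrak g\cap\mathrm M_n(\mathbf Z)$.*

*Proof.* There are finitely many possibilities for $G_{\mathbf C}$ up to conjugacy, so $\deg G$ is bounded. The degree of $G_\ell$, counted with multiplicity, is at most $\deg G$. The multiplicity of a group scheme in characteristic $\ell$ is a power of $\ell$, so here it is $1$. The assertions follow. □

Suppose $M\subseteq\mathrm{SL}_n(\mathbf Z)$ has connected semisimple Zariski closure $\mathbf M$, with Lie algebra $\mathfrak m$. We call $\ell$ *good* for $M$ if the closure of $\mathbf M$ over $\mathbf Z_\ell$ is a semisimple group scheme, and $[\mathbf M_\ell(\mathbf F_\ell):M_\ell]$ is at most the first bound in Theorem 3.2.

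**Lemma 3.8.** *Suppose $M$ is generated by matrices with entries of absolute value at most $e^D$. Then at most $cD$ primes fail to be good.*

*Proof.* Fix a sufficiently large bounded integer $k$, and consider polynomials of degree at most $k$ in the matrix entries. The span of the evaluation functionals at words of length at most $j$ stops growing at a bounded $j$. So the space of such polynomials vanishing on $M$ is the kernel of an integer matrix of bounded size, with entries at most $e^{cD}$.

Exclude the primes dividing a nonzero minor of maximal size of this matrix. Then every polynomial over $\bar{\mathbf F}_\ell$ of degree at most $k$ which vanishes on $M_\ell$ vanishes on $\mathbf M_\ell$.

For $k$ large, the kernel generates the ideal of $\mathbf M$. Hence $\mathfrak m$ has a basis of integer matrices with entries at most $e^{cD}$. Exclude also the primes dividing the determinant of the trace form on $\mathfrak m\cap\mathrm M_n(\mathbf Z)$. We have now excluded at most $cD$ primes.

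The Lie algebra of the unipotent radical of $\mathbf M_\ell$ lies in the kernel of the trace form, so $\mathbf M_\ell^0$ is reductive. A smooth affine $\mathbf Z_\ell$-group with connected generic fiber, whose special fiber has reductive identity component, is a reductive group scheme (Theorem 1.2 of [22]). This gives the first condition.

Apply Theorem 3.2 to $M_\ell$. For a bounded $j\ge1$ we have $[x^j,y^j]\in S$ for all $x,y\in M_\ell$. This condition has bounded degree in each variable, so it holds for all $x,y\in\mathbf M_\ell$. The $j$-th powers are dense and $\mathbf M_\ell$ is perfect. Therefore $\mathbf M_\ell\subseteq S$, which gives the second condition. □

**Lemma 3.9.** *Suppose $\ell$ is good for $M$.*

(a) *A proper closed subset of $\mathbf M_\ell$ defined by equations of bounded degree contains at most $c\,\#M_\ell/\ell$ elements of $M_\ell$.*

(b) *Suppose $G\subseteq\mathbf M$ is a connected semisimple $\mathbf Q$-subgroup containing no nontrivial connected normal $\mathbf Q$-subgroup of $\mathbf M$. Then every closed normal subgroup of $\mathbf M_\ell$ over $\bar{\mathbf F}_\ell$ which lies in $G_\ell$ is finite and central.*

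*Proof.* The subset in (a) has at most $c\ell^{\dim\mathbf M-1}$ rational points, while $\#M_\ell\ge(\ell-1)^{\dim\mathbf M}/c$.

If (b) fails, then $G_\ell$ contains a simple factor of $\mathbf M_\ell$. Work with the integral Lie algebras over a finite unramified extension of $\mathbf Z_\ell$. Then $\mathfrak m=\mathfrak a\oplus\mathfrak b$ is a sum of ideals, with $0\ne\mathfrak a=[\mathfrak a,\mathfrak a]$ and $\mathfrak a\subseteq\mathfrak g+\ell\mathfrak m$. Let $\mathfrak g_j=\mathfrak g\cap(\mathfrak a\oplus\ell^j\mathfrak b)$. By Nakayama's Lemma, $\mathfrak g_1$ projects onto $\mathfrak a$. Since $[\mathfrak g_1,\mathfrak g_j]\subseteq\mathfrak g_{j+1}$, so does every $\mathfrak g_j$. By compactness, $\mathfrak a\subseteq\mathfrak g$.

The largest ideal of $\mathfrak m$ contained in $\mathfrak g$ commutes with field extension. It is therefore nonzero over $\mathbf Q$, a contradiction. □

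**Lemma 3.10.** *Suppose $W$ is as in Definition 2.4, with positive dimension and degree at most $D$.*

(a) *For each $P\ge1$ there is a prime $\ell\ge P$, with $\ell\preceq DP$, which is good for $M_W$ and for $M_W^+$.*

(b) *Some curve in $W^\circ$ gives, by the (first) projection to $X$, a family of degree $\preceq D$ with monodromy group $M_W^+$.*

*Proof.* Fix a finite cover of $Y_0$ by contractible semialgebraic open sets, and trivialize the local systems on them. Only finitely many transition matrices occur. By the Thom–Milnor bound, the intersections of these sets with $W^\circ$ have $\preceq D$ connected components in all. A spanning tree of their incidence graph shows that $M_W$ is generated by products of $\preceq D$ transition matrices. Now (a) follows from Lemma 3.8 and Chebyshev's estimate.

For (b), take a general linear section of dimension one. Its fundamental group surjects onto $\pi_1(W^\circ)$ by the Lefschetz theorem. □

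## 4. An auxiliary hypersurface

Suppose $W$ is as in Definition 2.4, with dimension $r\ge1$, and $W'\to W^\circ$ is a connected étale cover of degree $n$. Let $\bar W$ and $\bar W'$ be the normalizations of $W$ in $\mathbf C(W)$ and $\mathbf C(W')$.

Suppose $\mathcal S$ is a set of prime divisors of $\bar W'$ lying over $\Xi$. We say $\mathcal S$ has *density at most* $\varepsilon$ if, for every prime divisor $\xi$ of $\bar W$,
$$\sum_{\xi'\in\mathcal S,\ \xi'\mapsto\xi}e(\xi'/\xi)\,[\mathbf C(\xi'):\mathbf C(\xi)]\le\varepsilon n.$$
An *$\mathcal S$-point* is a point of $\bar W'$ over $\Xi$ such that every component of the inverse image of $\Xi$ through it belongs to $\mathcal S$.

**Theorem 4.1.** *There is a bounded constant $c_0$ with the following property. Suppose $\deg W\le D$, and $\mathcal S$ has density at most $(2D)^{-c_0}$. Then there is a hypersurface of degree $\preceq nD$, not containing $W$, which contains the image of every nonconstant morphism $T\to\bar W'$ from a smooth projective connected curve that sends at least $\deg(T)/D$ points to $\mathcal S$-points.*

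It is essential below that the required density does not depend on $n$.

*Proof.* Take a general linear projection $W\to\mathbf P^r$. The composition $p:\bar W'\to\mathbf P^r$ is finite of degree $n_1=n\deg W$. There is a squarefree form $b$ of degree $\beta\preceq D$ which vanishes on the image of $W-W^\circ$ and on the branch locus of $W^\circ\to\mathbf P^r$. Then $p$ is étale where $b\ne0$.

We first show that
$$\dim H^0(\bar W',\mathcal O(\beta))\ge n_1.\tag{2}$$
Let $\tilde p:\tilde W\to\mathbf P^r$ be the map from a resolution of $\bar W'$. By the Grauert–Riemenschneider and Kawamata–Viehweg vanishing theorems, the rank $n_1$ sheaf $\tilde p_*\omega_{\tilde W}(r+1)=\tilde p_*\omega_{\tilde W/\mathbf P^r}$ is $0$-regular. It is therefore globally generated (§1.8 and §4.3 of [16]). Its sections are rational functions with a pole of order less than $e$ along each prime divisor of $\bar W'$ with ramification index $e$. Multiplying them by $b$ gives (2).

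Choose general affine coordinates $(t_1,t')$, with $t'\in\mathbf C^{r-1}$. We may assume $b$ is monic of degree $\beta$ in $t_1$. Let $\Delta(t')$ be its discriminant. In the estimates below, implied constants may depend on everything except $t'$.

The roots of $b(\cdot,t')$ are $O(1+|t'|)$. The product formula for $\Delta$ then shows that their mutual distances are $\gg|\Delta(t')|(1+|t'|)^{-\beta^2}$.

Suppose $\xi'\in\mathcal S$ has ramification index $e$ over $\mathbf P^r$. Over the set where $\Delta\ne0$, it is a connected finite étale cover of $t'$-space, say of degree $\mu$. Near its points, $\bar W'$ has coordinates $(s,t')$ with $s^e=t_1-\alpha(t')$, where $\alpha$ is a root of $b$. Expand $F\in H^0(\bar W',\mathcal O(\beta))$ as $\sum F_j(t')s^j$. The functions $F_j^e$ do not depend on the choice of $s$.

Let $a$ be a positive integer, and let $\kappa=\beta+a\beta^2$. Since $F=O((1+|t_1|+|t'|)^\beta)$, Cauchy's inequality gives
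$$\Delta^aF_j=O\big((1+|t'|)^\kappa\big)\qquad(j<ae).\tag{3}$$

Choose a product grid in $\mathbf C^{r-1}$, with $\kappa+1$ values in each coordinate, on which $\Delta\neq0$. Impose the linear conditions that $F_j=0$ for $j<ae$, at all points of each $\xi'\in\mathcal S$ above the grid.

By (3), the product of $(\Delta^aF_j)^e$ over the $\mu$ sheets is a polynomial of degree at most $\kappa e\mu$. Under these conditions it vanishes to order at least $e\mu$ at every grid point. By the Schwartz–Zippel Lemma with multiplicities, it is zero. (For $r=1$ this is immediate.) Thus $F$ vanishes to order at least $ae$ along $\xi'$.

The sum of $e\mu$ over all prime divisors above $b=0$ is $n_1\beta$. By the density hypothesis, the number of conditions is at most
$$a(\kappa+1)^{r-1}(2D)^{-c_0}n_1\beta .$$
Each component of the pullback of $\Xi$ to $\bar W$ has multiplicity at most $cD$, as one sees by taking degrees. Take $a=\lceil cD\rceil\,a_1$, where $a_1=\lfloor\beta D\rfloor+1$. Then $a,\kappa,\beta\preceq D$, so for $c_0$ large there are fewer than $n_1$ conditions. By (2), some $F\ne0$ satisfies them.

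Since $\bar W'$ is normal, near each $\mathcal S$-point $F$ is divisible by the $a_1$-th power of a local equation of $\Xi$. On a curve $T$ as in the statement, $F$ therefore has more than $\beta\deg T$ zeros, and so vanishes. The norm of $F$ is a nonzero form of degree $n_1\beta$ on $\mathbf P^r$. It defines the required hypersurface. □

We will use the following covers. Given a family $\varphi$ and a prime $\ell$, let $\Pi=G_\ell(\mathbf F_\ell)$, and let $X_\Pi\to X$ be the étale cover with fiber $\mathrm{Sp}(\Lambda/\ell\Lambda)/\Pi$. Since $\Gamma_\ell\subseteq\Pi$, the trivial coset gives a lift of $\varphi$ to $X_\Pi$.

**Remark 4.2.** Suppose $Y$ is of the second kind, and $W'$ is a component of the pullback of $X_\Pi\times X_\Pi$. Then $\bar W'\to\bar W$ is étale over $Y_0$. Points over $\Xi\cap Y_0$ map to $X_\Pi\times_XX_\Pi$, in which the diagonal is open and closed. Call a point *diagonal* if it maps to this diagonal.

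A prime divisor over $\Xi$ passing through a diagonal point consists, over $Y_0$, of diagonal points. Further, for each prime divisor $\xi$ of $\bar W$ over $\Xi$, the number of diagonal points in a fiber is constant on the part of $\xi$ over $Y_0$.

## 5. Curves of bounded degree

In this section $Y$ is of the second kind. For a nonconstant family $\varphi$, let $\Sigma_\varphi\subseteq Y$ be the strict transform of the closure of $\varphi(U)\times\varphi(U)$. Define $\mathbf N_W$ by letting $\mathbf N_W\times1$ be the identity component of $\mathbf M_W\cap(\mathrm{Sp}(V)\times1)$. It is normal in $\mathbf M_W^+$.

If $\Sigma_\varphi$ lies in $W$ and meets $W^\circ$, we take the base point in the image of $U\times U$. Then $\Gamma\times\Gamma\subseteq M_W$, so $G\subseteq\mathbf N_W$.

**Theorem 5.1.** *For each $D$ there is a set of $\preceq D$ subvarieties of $Y$, each of degree $\preceq D$, with the following property. For every nonconstant family $\varphi$ of degree at most $D$, some $W$ in the set satisfies $\Sigma_\varphi\subseteq W$, $\Sigma_\varphi\cap W^\circ\neq\emptyset$, and $G=\mathbf N_W$.*

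*In particular, the triples $(\Lambda,\psi,G)$ of these families fall into $\preceq D$ isomorphism classes.*

*Proof.* Suppose $W$ has degree at most $D_1$, where $D_1\ge cD$. We will find $\preceq D_1$ hypersurfaces of degree $\preceq D_1$, none containing $W$, such that every $\Sigma_\varphi\subseteq W$ either satisfies the conclusion for $W$ or lies in one of them. The theorem then follows by starting with $Y$ and repeatedly passing to components of the intersections. There are at most $\dim Y$ steps, and Bézout's theorem controls the number and degrees of the components.

One hypersurface is that of Definition 2.4. It remains to treat the $\varphi$ such that $\Sigma_\varphi$ meets $W^\circ$ and $\dim G<\dim\mathbf N_W$. By Lemma 3.10a, fix a prime $\ell\preceq D_1$ which is good for $M_W$ and exceeds a large bounded power of $2D_1$.

Given $\varphi$, let $W'$ be the component of the pullback of $X_\Pi\times X_\Pi$ to which $U\times U$ lifts. Let $\mathcal S$ consist of the prime divisors over $\Xi$ containing a diagonal point. By Lemma 3.7, there are $\preceq\ell$ possibilities for $\Pi$, and hence for $(W',\mathcal S)$. Each cover has degree $\preceq\ell$.

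A fiber of $W'\to W^\circ$ is the $(M_W)_\ell$-orbit of $(\Pi,\Pi)$. Project this orbit to the second coset. The nonempty fibers of this projection all have the same size, which is at least
$$\frac{\#\big((M_W)_\ell\cap(\mathrm{Sp}\times1)\big)}{\#\Pi}\ \ge\ \frac{\ell^{\dim\mathbf N_W}}{c\,\ell^{\dim G}}\ \ge\ \frac\ell c .$$
The same holds above every point of $\bar W$ over $Y_0$. Above a point over $\Xi\cap Y_0$, each fiber of this projection contains at most one diagonal point. Thus $\mathcal S$ has density at most $c/\ell$.

For general $y\in U$, the curve $T=C\times\{y\}$ lifts to $\bar W'$ and has degree at most $D_1$. By Remark 4.2, $(y,y)$ maps to an $\mathcal S$-point. The hypersurface of Theorem 4.1 therefore contains all these curves, and hence contains $\Sigma_\varphi$. □

**Proposition 5.2.** *Suppose $\varphi$ is a rigid family of degree at most $D$. Then $E=\operatorname{End}_\Gamma(\Lambda)$ has discriminant $\preceq D$.*

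*Proof.* By rigidity, the $\psi$-adjoint $*$ is a positive involution of $E$. Put $|x|^2=\operatorname{tr}(x^*x)$. Let $P\preceq D$ be a parameter chosen below. Let $E_0$ be the intersection of $E$ with the $\mathbf Q$-algebra generated by the $x\in E$ with $|x|^2\le8gP^2$. This algebra is $*$-stable, and hence semisimple. It is spanned by products of boundedly many generators, so $\operatorname{disc}E_0\preceq P$.

It suffices to show that $E_0=E$. If not, choose $x\in E$ with primitive image in $E/E_0$.

Suppose $a\ge5$ is prime. For the sum of four squares, $\mathbf F_a^4=I\oplus I'$ is a sum of two totally isotropic planes. Let
$$S_a\subset(\Lambda/a\Lambda)\otimes I\cong(\Lambda/a\Lambda)^2$$
be the graph of $x$, and let $S_a'$ be its annihilator in $(\Lambda/a\Lambda)\otimes I'$. Then $S_a\oplus S'_a$ is a $\Gamma$-stable Lagrangian subspace of $\Lambda^4/a\Lambda^4$. On its inverse image $\Lambda_a\subset\Lambda^4$, the form $a^{-1}\psi^{\oplus4}$ is perfect. Thus $\Lambda\oplus\Lambda_a$ defines a rigid family of dimension $5g$ and degree at most $cD$.

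By Theorem 5.1, the corresponding triples fall into $\preceq D$ classes, independently of $a$ and $x$. The same is true if we also record the decomposition $\Lambda\oplus\Lambda_a$. Indeed, it is given by a self-adjoint idempotent, which is a vector of bounded length in an integral Euclidean lattice of bounded rank. There are boundedly many such vectors.

At most $c\log(2P)$ primes divide $\operatorname{disc}E_0$. So for a suitable $P\preceq D$, there are distinct primes $a,a'\in[5,P]$, not dividing $\operatorname{disc}E_0$, which give the same class.

Let $(h_0,h_1):\Lambda\oplus\Lambda_a\to\Lambda\oplus\Lambda_{a'}$ be an isomorphism of these data. It normalizes the diagonally acting group $G$. Hence $h=a\,h_1(h_0^{-1})^{\oplus4}$ commutes with $G$. Further, $h\Lambda^4=h_1(a\Lambda^4)$ is a sublattice of $\Lambda_{a'}$ whose index is a power of $a$, and $h^*h=aa'$. Therefore $h\in\mathrm M_4(E_0)$, and the image of $h$ modulo $a'$ is $S_{a'}\oplus S'_{a'}$.

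Projecting to $S_{a'}$ gives rows $u,v$ of length $4$ over $E_0/a'E_0$ such that $v=xu$ and $u:(\Lambda/a'\Lambda)^4\to\Lambda/a'\Lambda$ is surjective. The algebra $E_0/a'E_0$ is semisimple and acts faithfully. The right ideal generated by the entries of $u$ is therefore generated by an idempotent which acts surjectively, that is, by $1$. So $u$ has a right inverse over this algebra. It follows that $x\in E_0+a'E$, contradicting the choice of $x$. □

**Proposition 5.3.** *Suppose $\varphi$ is a nonconstant family of degree at most $D$. Then there is a rigid family of degree $\preceq D$, with lattice $\Lambda^2$, whose algebraic monodromy group contains the diagonally acting group $G$ as a normal subgroup.*

*Proof.* Let $J$ be the centralizer of $G$ in $\mathrm{Sp}(V^2)$, and let $\mathfrak j$ be its Lie algebra. Let $\tau\in\mathfrak H_{2g}$ be a period point of $\varphi\oplus\varphi$. Translating the period map of $\varphi\oplus\varphi$ by $z\in J(\mathbf R)^0$ gives a family with the same monodromy and an isomorphic real variation. Its degree is at most $cD$.

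Apply Theorem 5.1 to each translate. We obtain a subvariety $W$, a group $G^+=\mathbf M_W^+$ in which $G$ is normal, and an orbit $\Omega^+\ni z\tau$ attached to $W^\circ$ by Theorem 3.1c. Each $W$ determines $(G^+,\Omega^+)$ up to integral conjugacy, so only countably many pairs occur. By Baire's theorem and analyticity, one $\Omega^+$ contains all of $J(\mathbf R)^0\tau$. Comparing tangent spaces at $\tau$ gives $\mathfrak j^{1,-1}\subseteq\mathfrak g^+_{\mathbf C}$.

Take the family given by Lemma 3.10b for this $W$. The Hodge structure on the commutant of $G^+$ is constant on $\Omega^+$, so we may check rigidity at $\tau$.

Let $E=\operatorname{End}_G(V_{\mathbf C})$. Suppose $f=(f_{ij})\in\mathrm M_2(E)$ commutes with $G^+$ and has type $(-1,1)$. For $e\in E^{1,-1}$, it commutes with
$$z_e=\begin{pmatrix}0&e\\-e^*&0\end{pmatrix}\in\mathfrak j^{1,-1}.$$
The images of $fz_e$ and $z_ef$ have different Hodge types, so $fz_e=0$. Hence $f_{ij}E^{1,-1}=0$. The adjoint of $f_{ij}$ for the Hodge metric lies in $E^{1,-1}$, so $f_{ij}=0$. □

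**Theorem 5.4.** *Suppose $\varphi$ is a family of degree at most $D$, and $N$ is a connected normal $\mathbf Q$-subgroup of $G$. Then $\operatorname{disc}\mathcal O(N,\Lambda)\preceq D$.*

*Proof.* We may assume $\varphi$ is nonconstant. A connected normal subgroup of a semisimple group is a product of simple factors. So $N$ remains normal in the group of Proposition 5.3. Since $\mathcal O(N,\Lambda^2)=\mathcal O(N,\Lambda)$, we may assume $\varphi$ is rigid.

The family of Lemma 3.6 is then rigid of degree $\preceq D$. By Proposition 5.2, Lemma 3.3b, and the double commutant theorem, $\mathbf Z[\Gamma]=\mathcal O(G,\Lambda_2)$ has discriminant $\preceq D$. Now apply Lemma 3.4. □

## 6. Curves of bounded gonality

**Theorem 6.1.** *Suppose $\varphi$ is a nonconstant family on a curve of gonality at most $d$. Then there is a family of degree $\preceq d$, with the same lattice and with algebraic monodromy group $G^+\supseteq G$, such that $G$ contains a nontrivial connected normal $\mathbf Q$-subgroup of $G^+$.*

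*Proof.* Replacing $C$ by the normalization of its image does not change $G$ or increase the gonality. So assume $\varphi$ is birational onto its image, and $U=\varphi^{-1}(X)$.

Let $h$ be the degree of $\varphi$, let $q$ be the genus of $C$, and let $s=\#(C-U)$. Choose $f:C\to\mathbf P^1$ of degree between $1$ and $d$. Let $\rho=\sum_{v\in U}(e_v-1)$ be its total ramification on $U$. The Riemann–Hurwitz formula and Theorem 3.1d give
$$\rho+ds\ge2q-2+s\ge h/c.$$
Thus one of the following two cases holds. In each we construct a curve $T\to Y$ with at least $\deg(T)/(2d)^c$ *marked points*, all lying over $\Xi$.

*Case 1: $s\ge h/(cd)$.* The total intersection multiplicity of $C$ with the boundary is at most $ch$. So at least half the points of $C-U$ have multiplicity at most $cd$. At these points there are $\preceq d$ possibilities for the vector $\nu$ of multiplicities along the boundary components. Mark the points with the most frequent $\nu$. Let $Z$ be the intersection of the components with $\nu_i>0$, let $Y$ be the blow-up along $Z$, and let $T=C$.

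*Case 2: $\rho\ge h/c$.* Let $Y$ be of the second kind. The curve $C\times_{\mathbf P^1}C$ has fewer than $d$ components other than the diagonal. Each has degree at most $cdh$ in $Y$. Together they have $e_v-1$ branches at $(v,v)$, of the form $w\mapsto(w,\zeta w)$ with $\zeta^{e_v}=1$, for a suitable local coordinate $w$. Let $T$ be the normalization of a component having at least $\rho/d$ such branches with $v\in U$, and mark the corresponding points.

Starting with $W=Y$, suppose $W$ contains the image of $T$ and has degree at most $D\preceq d$. Enlarge $D$ so that $D\ge d$ and there are at least $\deg(T)/D$ marked points.

If $T$ misses $W^\circ$, replace $W$ by a component of $W-W^\circ$ containing its image. Otherwise, with a base point on $T$, we have $G\subseteq\mathbf M_W^+$. If $G$ contains a nontrivial connected normal $\mathbf Q$-subgroup of $\mathbf M_W^+$, then Lemma 3.10b finishes the proof.

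Suppose it does not. We will show that $T$ maps into a hypersurface of degree $\preceq D$ not containing $W$. We can then replace $W$ by a subvariety of smaller dimension and degree $\preceq D$. Since this can happen only boundedly often, the theorem will follow.

Drop the subscript $W$. Choose $\ell\preceq D$, good for $M$ and $M^+$, and exceeding a large bounded power of $2D$. Let $W'$ be the component of the pullback of $X_\Pi$ (respectively, $X_\Pi\times X_\Pi$) to which $T$ lifts. Let $\mathcal S$ consist of the prime divisors of $\bar W'$ over $\Xi$ which contain the image of a marked point. The marked points map to $\mathcal S$-points. By Theorem 4.1, it suffices to show that $\mathcal S$ has density at most $c/\ell$.

*The density in Case 1.* Let $\theta_i$ be the local monodromies along the boundary components. Then $\theta=\prod\theta_i^{\nu_i}$ is a unipotent automorphism of the local system on $\mathcal U\cap X$, for some neighborhood $\mathcal U$ of $Z$. At a marked point it is the local monodromy of $\varphi$. It is nontrivial, since otherwise $\varphi$ would extend into $X$ there. In a suitable integral basis its entries are $\preceq d$, so it is nontrivial modulo $\ell$.

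Suppose $\xi\subset\bar W$ lies below a member of $\mathcal S$. Let $\mathcal V$ be the connected component containing $\xi$ of the inverse image of $\mathcal U$ in $\bar W$. Since $\bar W$ is normal, $\mathcal V\cap W^\circ$ is connected. Over it, the points of $W'$ fixed by $\theta$ form a subcover, of some degree $n_0$.

By normality, the closure of this subcover is open and closed in the inverse image of $\mathcal V$ in $\bar W'$. It contains the marked points over $\mathcal V$, because the sheet of $T$ is fixed by local monodromy. Hence it contains every member of $\mathcal S$ over $\xi$. The sum defining the density at $\xi$ is therefore at most $n_0$.

Computing near a marked point, $n_0/n$ is the proportion of $m\in M_\ell$ with $m^{-1}\theta m\in G_\ell$. If this held for all $m\in\mathbf M_\ell$, then $\theta$ would be central in $\mathbf M_\ell$ by Lemma 3.9b. This is impossible for a nontrivial unipotent element. So $n_0/n\le c/\ell$ by Lemma 3.9a.

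*The density in Case 2.* By Remark 4.2, it suffices to bound the proportion of diagonal points in the fiber through a marked point. Move the base point along $T$ to this marked point. This is permissible since the part of $\bar W$ over $Y_0$ is normal, and so has the same monodromy as $W^\circ$.

The two local systems now have the same fiber $\Lambda$. The proportion in question is that of the $(m_1,m_2)\in M_\ell$ with $m_1^{-1}m_2\in G_\ell$. By Lemma 3.9a, we need only rule out the possibility that
$$\chi(m):=m_1^{-1}m_2\in G_\ell\qquad\text{for all }m\in\mathbf M_\ell.\tag{4}$$

Suppose (4) holds. The first projection maps $\mathbf M_\ell$ onto $\mathbf M_\ell^+$, by counting points. The identity
$$\chi(mm')=m_1'^{-1}\chi(m)m_1'\,\chi(m')$$
shows that all $\mathbf M_\ell^+$-conjugates of $\chi(m)$ lie in $G_\ell$. By Lemma 3.9b, $\chi$ has finite image. Since $\mathbf M_\ell$ is connected, $\chi=1$. Thus every integral element $(y_1,y_2)$ of $\mathfrak m$ satisfies $y_1\equiv y_2\pmod\ell$.

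Let $\mathfrak t\subseteq\mathfrak m$ be the Lie algebra of the algebraic monodromy group of $T$. Both its projections are $\mathfrak g$, since both maps $T\to C$ are finite. Apply the congruence to primitive integral elements of $\mathfrak t$. It shows that $\mathfrak t$ is the graph of an automorphism $\alpha$ of $\mathfrak g$, which preserves the lattice of $\ell$-integral elements and is the identity on it modulo $\ell$.

By Theorem 3.1a, $\alpha$ carries the Hodge structure on $\mathfrak g$ at $w$ to that at $\zeta w$. Hence $\alpha^{e_v}$ has type $(0,0)$ near $v$, and therefore on the whole universal cover of $U$. By Theorem 3.1b, it commutes with the inner automorphisms of the semisimple algebra $\mathfrak g$. So $\alpha^{e_v}=1$. By Minkowski's lemma, $\alpha=1$.

The monodromy of $T$ is therefore diagonal. By Theorem 3.1b, the identity of $\Lambda$ extends to an isomorphism of the two variations on $T$. It respects polarizations and level structures, so the two maps from $T$ to $\bar X$ coincide. Since $\varphi$ is birational onto its image, $T$ is the diagonal. This contradiction rules out (4). □

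**Proposition 6.2.** *Suppose $\varphi$ is a family on a curve of gonality at most $d$. Then $\operatorname{disc}\mathcal O(G,\Lambda)\preceq d$.*

*Proof.* We use induction on $\dim G$, which is bounded. The case $G=1$ is trivial. Otherwise, Theorems 6.1 and 5.4 give a nontrivial connected normal $\mathbf Q$-subgroup $N$ of $G$ with $\operatorname{disc}\mathcal O(N,\Lambda)\preceq d$.

The subgroup in Lemma 3.5 defines a cover of $U$ of gonality $\preceq d$. By Theorem 3.1c, the period map has an $N'$-component, which is holomorphic and equivariant for $u'$. It defines a family on this cover with lattice $\Lambda$ and algebraic monodromy group $N'$. By induction, $\operatorname{disc}\mathcal O(N',\Lambda)\preceq d$.

The image of $\mathcal O(N,\Lambda)\otimes\mathcal O(N',\Lambda)$ is an order of $\mathbf Q[G]$ contained in $\mathcal O(G,\Lambda)$. Now apply Lemma 3.3a. □

**Theorem 6.3.** *For each $g$ there is a constant $c$ with the following property. Suppose $K$ is the function field of a complex curve of gonality $d$, and $A$ is a $g$-dimensional abelian variety over $K$. Then the monodromy ring of $A$ has discriminant at most $(2d)^c$.*

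*Proof.* Replacing $A$ by $(A\times A^t)^4$ does not change the monodromy ring, so assume $A$ is principally polarized. Let $\Gamma'\subseteq\Gamma$ be the kernel of reduction modulo $3$. Its index $j$ is bounded, and it is the monodromy group of a family on a curve of gonality at most $jd$. By Lemma 3.6 and Proposition 6.2, $\operatorname{disc}\mathbf Z[\Gamma']\preceq d$.

The ring $\mathbf Z[\Gamma]$ is a quotient of the crossed product of $\mathbf Z[\Gamma']$ by $\Gamma/\Gamma'$. The regular trace of the crossed product vanishes on the components of nontrivial cosets. Its discriminant is therefore a bounded multiple of $(\operatorname{disc}\mathbf Z[\Gamma'])^j$. Apply Lemma 3.3a. □

## 7. Sharpness

The bounds in §8 must grow at least linearly with $d$. The curve $X_0(\ell)$ has gonality at most $\ell+1$, and over its function field there are two non-isotrivial elliptic curves for which the least degree of an isogeny is $\ell$.

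The next result shows that the polarization bound fails for abelian varieties assumed only to have zero trace, even up to isogeny. The construction is a variant of Faltings' non-rigid example in [7]; see also [25] and [29].

**Proposition 7.1.** *There is a complex function field $K$ such that, for all but finitely many primes $\ell$, there is an $8$-dimensional abelian variety over $K$ with zero $K/\mathbf C$-trace, in whose $K$-isogeny class every $K$-polarization has degree divisible by $\ell$.*

*Proof.* Let $F$ be a real quadratic field with real places $\sigma_1,\sigma_2$. Let $B_1$ be a quaternion algebra over $F$, split at $\sigma_1$ and ramified at $\sigma_2$. Write $B^1$ for the group of elements of norm one in a quaternion algebra $B$. Let $\Gamma\subset B_1^1$ be a torsion-free congruence subgroup, and let $K$ be the function field of the corresponding Shimura curve.

Suppose $\ell$ is odd and unramified in $F$, and $\mathbf Z_\ell[\Gamma]\cong\mathrm M_2(\mathcal O_F\otimes\mathbf Z_\ell)$. This excludes finitely many primes. Choose a prime $\lambda\mid\ell$ of $F$, and let $B_2$ be the quaternion algebra ramified exactly at $\sigma_1$ and $\lambda$.

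The algebra $B_1\otimes_FB_2$ has index $2$, so its simple module $V$ has dimension $8$ over $F$. Over $\bar F$ it is the tensor product of the two standard representations and a plane. Thus $V$ has an alternating $F$-bilinear form $\Psi$ invariant under $B_1^1\times B_2^1$, which is nondegenerate and unique up to scalars.

At $\sigma_i$, the form $\Psi$ is the tensor product of the area form on $\mathbf R^2$ and a definite form on $\mathbf R^4$. It polarizes a half-plane of complex structures $j_i\in B_i\otimes_{\sigma_i}\mathbf R$. Fix $j_2$ and let $j_1$ vary. With a suitable sign for $\Psi$ and any $\Gamma$-stable lattice, we obtain an $8$-dimensional abelian variety over $K$. Its trace is zero since $V^\Gamma=0$.

A $\Gamma$-invariant rational form which is compatible with every choice of $j_2$ is invariant under $B_2^1$ at $\sigma_2$, and hence, by rationality, under all of $B_2^1$. Choose $j_2$ outside the countably many proper analytic subsets defined by the other forms. Then every $K$-polarization in the isogeny class has the form $\operatorname{tr}_{F/\mathbf Q}(a\Psi)$ with $a\in F^\times$.

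We have $V_\lambda=F_\lambda^2\otimes B_{2,\lambda}$, and $a\Psi$ is the area form tensored with a multiple of the norm form. Every $\Gamma$-stable lattice has $\lambda$-component $\mathcal O_{F,\lambda}^2\otimes L$. If a polarization had degree prime to $\ell$, then $L$ would be a unimodular quadratic lattice of rank $4$, and hence isotropic. But the norm form of the division algebra $B_{2,\lambda}$ is anisotropic. □

## 8. Congruences, isogenies, and polarizations

In this section $K$ is the function field of a complex curve of gonality $d$, and $c$ depends only on $g$.

**Theorem 8.1.** *Suppose $A$ and $A'$ are abelian varieties over $K$ of dimension at most $g$. Let $\Gamma$ be the monodromy group of $A\times A'$.*

(a) *There is a positive integer $\delta\le(2d)^c$ which, for every $m$, kills the cokernel of*
$$\operatorname{Hom}_\Gamma(\Lambda,\Lambda')\to\operatorname{Hom}_{\operatorname{Gal}(\bar K/K)}(A[m],A'[m]).$$

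(b) *Suppose $A[m]\cong A'[m]$ as Galois modules for some $m>(2d)^c$. Then $\Lambda_{\mathbf Q}\cong\Lambda'_{\mathbf Q}$ as $\Gamma$-modules. If $A$ has no unitary part, or if $A\times A'$ is rigid, then $A$ and $A'$ are $K$-isogenous.*

*Proof.* Let $\delta=\operatorname{disc}\mathbf Z[\Gamma]$. By Theorem 6.3, $\delta\preceq d$. A Galois homomorphism $A[m]\to A'[m]$ is a $\Gamma$-homomorphism $\Lambda/m\Lambda\to\Lambda'/m\Lambda'$. Lift it to a $\mathbf Z$-linear map $f:\Lambda\to\Lambda'$. By (1), the map $f'=\sum x_i\circ f\circ(\delta y_i)$ is $\Gamma$-linear and congruent to $\delta f$ modulo $m$. This proves (a).

If $f$ is invertible modulo $m$ and $m>\delta^{2g}$, then $\det f'\not\equiv0\pmod m$. So $f'$ is a rational isomorphism. Under either additional hypothesis it is an isogeny, by Remark 2.2. □

Taking $A$ constant and $A'$ of trace zero in (a) recovers the torsion theorem of [17].

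**Theorem 8.2.** *Suppose $A$ is a rigid $g$-dimensional abelian variety over $K$. Then:*

(a) $\operatorname{disc}\operatorname{End}_K(A)\le(2d)^c$;

(b) *if $A'$ is $K$-isogenous to $A$, there is a $K$-isogeny $A\to A'$ of degree at most $(2d)^c$;*

(c) *$A$ has a $K$-polarization of degree at most $(2d)^c$.*

*Proof.* By rigidity, every $\Gamma$-linear map between $\Gamma$-stable lattices in $V$ comes from a homomorphism of abelian varieties. So (a) and (b) follow from Theorem 6.3 and Lemma 3.3b,c.

Powers and isogeny factors of $A$ are rigid. By (b), it suffices to prove (c) when $A$ is $K$-simple. Apply (b) to $A^8$ and the principally polarized variety $(A\times A^t)^4$. Pulling back gives a polarization $\lambda$ on $A^8$ of degree $\preceq d$.

Let $E=\operatorname{End}_K(A)$, an order of some rank $e$ in a division algebra. Fix any polarization $\lambda_0$ on $A$, with Rosati involution $*$. Write $\lambda=\lambda_0^{\oplus8}\circ h$, where $h\in\mathrm M_8(E_{\mathbf Q})$ is positive hermitian. Its determinant on $V^8$ is $\det h=\deg\lambda/(\deg\lambda_0)^8$.

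The positive quadratic form $Q(v)=\operatorname{tr}_V(v^*hv)$ on $E^8$ has determinant at most $c(\operatorname{disc}E)^8(\det h)^{e/2g}$. By Minkowski's theorem, there is $v\ne0$ with
$$Q(v)\le c\,(\operatorname{disc}E)^{1/e}(\det h)^{1/16g}.$$
Since $A$ is simple, $v:A\to A^8$ has finite kernel, so it pulls $\lambda$ back to a polarization on $A$. The eigenvalues of $v^*hv$ are positive, so the degree of this polarization is
$$\deg\lambda_0\cdot\det\nolimits_V(v^*hv)\ \le\ \deg\lambda_0\cdot Q(v)^{2g}\ \le\ c\,(\operatorname{disc}E)^{2g/e}(\deg\lambda)^{1/8}.$$
By (a), this is $\preceq d$. □

**Corollary 8.3.** *Suppose a positive integer $m$ divides the degree of every $K$-polarization in a $K$-isogeny class of rigid $g$-dimensional abelian varieties. Then $m\le(2d)^c$. In particular, over $\mathbf C(t)$ only finitely many such $m$ occur in each dimension.*
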